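# Fault-tolerant single-shot preparation of Kitaev's toric code in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prepare the toric code fault-tolerantly with a two-dimensional circuit of constant depth, using a bounded number of qubits per site and one round of measurements. Below a constant noise threshold the output is the desired code state up to a correctable error, except with a probability that decays as a stretched exponential in the code distance. As a consequence, planar surface codes admit single-shot error correction and constant-depth logical Clifford gates at constant qubit overhead.

## 1 Introduction

Topologically ordered states hold quantum information in a form that local disturbances can neither read nor erase. Kitaev's toric code [Kit03] is the simplest example, and its planar versions underlie most proposals for fault-tolerant quantum computers. The entanglement that makes these states useful also makes them slow to build, since a local unitary circuit needs a depth proportional to the linear size $L$ [BHV06]. Measurements remove this obstacle. One measures the stabilizers on a product state and pairs up the anyons that are found, all in constant depth. See [TVV23] for other states that can be reached in this way.

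This shortcut does not survive noise. One misreported outcome leaves an unpaired anyon behind, and a constant error rate leaves a gas of them. The standard remedy is to repeat the measurements of order $L$ times [DKLP02]. The repetition can be traded for a third spatial dimension [RBH05, BGKT20], and more generally for a number of ancillas per qubit that grows with the code [BL24]. Single-shot error correction is likewise known for three-dimensional codes [Bom15, KV22], or when checks of large weight can be measured [Cam19]. Transversal architectures avoid the repetition by decoding a whole algorithm at once, but they use long-range gates and do not produce a correctable code state in one step [Zho+25].

For two dimensions, Coane, Gu and Kubica [CGK26] recently showed that shallow circuits of the usual kind, which measure local operators and pair up anyons, fail to be fault-tolerant for the toric code and for many other quantum double models. The closest positive result is due to Harley and König [HK26]. They use a noisy constant-depth circuit in the plane to produce a Bell pair of constant fidelity between two distant qubits. To our knowledge it has remained open whether *any* noisy constant-depth circuit in two dimensions, with boundedly many qubits per site, can prepare a topological code.

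In this paper we construct such a circuit. The construction has a parallel in the classification of the anyon sectors of quantum double models by Bols and Vadnerkar [BV23]. Their proof rests on two facts. Inside a disc, the ground state is a uniform superposition over a gauge orbit that is fixed by a small amount of data. Any finite collection of violated constraints can be swept onto one site, after which only its total charge distinguishes the state from the vacuum.

A similar picture describes our circuit. Cut the lattice into large blocks. Each block can be filled in from a few coarse qubits, which carry its charges. Whatever goes wrong during the filling stays near the block and creates no net charge. Only the coarse qubits need protection, and they are so sparse that there is room to encode them. They form a toric code themselves, so the construction can be repeated at all scales without raising the density of qubits. All scales are then executed at once by teleportation.

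The individual tools have precedents. The filling step is a form of entanglement renormalization [DKLP02, AV08]. Such circuits were placed in the plane with bounded density in [BKE10], and run by teleportation in logarithmic depth in [LLKH22]. We use gate teleportation [GC99] in the language of fusion networks [Bar+23], Knill's error correction [Kni05], concatenation [AB08], and ancilla distillation [LZB17]. The self-similar organisation follows Gács [Gac01], and the decoding analysis adapts [DRS12, BH13]. What is new is the way in which the levels of concatenation are interleaved with the levels of renormalization, and the resulting threshold theorem.

Section 2 fixes the setting and states the results. Section 3 introduces networks. Section 4 describes the filling of blocks, and Section 5 the protection of the coarse qubits. Section 6 assembles the circuit and locates its residual error. In Section 7 we show that this error is correctable and prove the main theorems. Two elementary Lemmas are proven in the appendices.

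## 2 Setup and main results

### 2.1 Surface codes

We work on $\mathbb Z^2$ or on a torus $(\mathbb Z/n)^2$ with $n\ge3$. Vertices are also called sites. Distances are measured in the supremum norm, and $\mathcal B(x,r)$ is the closed ball.

A *shape* $\Sigma$ is a finite union of closed faces such that, around each vertex, the faces that belong to $\Sigma$ are consecutive. A whole torus is a shape. So is a *patch*, by which we mean a $3\times3$ square with its central face removed. We write $\Sigma_L$ for the complex obtained by cutting every face into $L\times L$ faces and rescaling to unit spacing.

Each edge of $\Sigma_L$ carries a qubit, stored at its left or lower endpoint. The surface code has stabilizer generators
$$A_v=\prod_{e\ni v}X_e,\qquad B_f=\prod_{e\in f}Z_e$$
for the vertices and faces of $\Sigma_L$. Each generator is assigned a site, and acts within distance one of it.

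A configuration of bits on the edges is *flat* if it sums to zero around every face. The code space has a basis labeled by $H^1(\Sigma;\mathbb F_2)$, consisting of the uniform superpositions of the flat configurations in each class. After choosing a basis of $H^1$, this defines an encoding isometry $V_L$ with real entries. A torus encodes two qubits and a patch encodes one. We also allow $\lambda$ copies of the code on top of each other, called *layers*, and keep the notation $V_L$.

### 2.2 Noisy one-shot circuits

A *one-shot circuit of size $C$* has at most $C$ qubits per site and consists of three stages:

1. at most $C$ time steps of single-qubit preparations and Clifford gates on one or two qubits, at sites within distance one of each other;
2. one time step of single-qubit measurements;
3. a Pauli operator on the output qubits, computed from all outcomes in polynomial time.

As usual, the classical computation is noiseless.

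Every preparation, gate, measurement and idle step is a *location*. Noise is *local stochastic of rate $p$* if the random set $F$ of faulty locations satisfies
$$\Pr[F\supseteq Y]\le p^{|Y|}$$
for all sets $Y$ of locations. At the faulty locations arbitrary operations may act, and these may share an environment.

Let $S$ be a set of sites. We say that the output is $\psi$ *up to errors on $S$* if, for every measurement record, the joint vector of output and environment is a sum of terms $E\psi\otimes\eta$ with Pauli operators $E$ supported on $S$. In Section 7.2 we specify a polynomial-time decoder. We call $S$ *correctable* if this decoder finds every Pauli operator supported on $S$ from its syndrome, up to a stabilizer. In that case noiseless decoding restores $\psi$ exactly.

### 2.3 Single-shot preparation and error correction

**Theorem 2.1.** *Fix a shape $\Sigma$ and a number of layers $\lambda$. For every sufficiently large integer $b$ there are constants $C$ and $p_0>0$ such that the following holds, with $\kappa=\log_b2$.*

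*For every $L=b^K$ with $K\ge3$ and every logical stabilizer state $\phi$ there is a one-shot circuit of size $C$ that prepares $V_L\phi$ in the absence of noise. To each set $F$ of faulty locations one can assign a set of sites $S(F)$ such that, under local stochastic noise of rate $p\le p_0$:*

1. *with probability at least $1-C(p/p_0)^{L^\kappa/4}$, the set $S(F)$ is correctable and the output is $V_L\phi$ up to errors on $S(F)$;*
2. *each site belongs to $S(F)$ with probability at most $Cp$.*

For a planar shape, the circuit stays within distance $L$ of the smallest rectangle containing $\Sigma_L$. In particular it uses $O(L^2)$ qubits, as does the code itself.

Now place $N$ patches at points of $4\mathbb Z^2$. A *Clifford step* consists of one-qubit Clifford gates and two-qubit Clifford gates between neighbouring patches, acting on disjoint patches.

**Theorem 2.2.** *There are $b$, $C$ and $p_0>0$ such that the following holds for all $L=b^K$ with $K\ge3$ and all $N,T$. Let $U$ be a product of $T$ Clifford steps. There is a sequence of $T$ one-shot circuits of size $C$ which, under local stochastic noise of rate $p\le p_0$, maps any code state $V_L\chi$ to $V_LU\chi$ up to errors on a correctable set, except with probability at most*
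$$CNT\,(p/p_0)^{L^\kappa/4},\qquad \kappa=\log_b2 .$$

The input may be entangled with a reference system. Taking all gates to be the identity gives a memory in which each round of error correction has constant depth and uses no outcomes from earlier rounds. Both Theorems are proven in Section 7.3.

## 3 Networks

In this section we introduce a way of writing Clifford circuits in which their depth becomes irrelevant. Only the density with which they can be drawn in the plane matters.

### 3.1 Components and fusions

Let $\Phi$ denote the standard maximally entangled state of two equal registers. A *component* is a set of at most four qubits in one of the states
$$|0\rangle,\qquad|+\rangle,\qquad(1\otimes U)\Phi\quad\text{with } U\in\{1,H,\sqrt Z,\mathrm{CNOT}\}.$$
A *fusion* is a Bell measurement of two qubits. We label its outcomes by Pauli operators $P$ modulo phases, so that it applies $\langle P|:=\langle\Phi|(1\otimes P)$. We write $u\propto v$ if $u$ is a multiple of $v$, possibly zero. For Pauli operators $E_1,E_2$ we have
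$$\langle P|(E_1\otimes E_2)\propto\langle PE_1E_2|.\tag{1}$$

**Definition 3.1.** A *network* consists of finitely many components, fusions on disjoint pairs of their qubits, and a *rule* that turns the outcomes into a Pauli correction on the remaining qubits, called the *outputs*. It *realises* $\psi$ if the corrected output is $\propto\psi$ for all outcomes. A *fault* on a component is a Pauli operator on its qubits.

We will use four standard properties.

**(N1)** If a network realises $\psi$, then in the presence of any faults its corrected output is $\propto E\psi$ for some Pauli operator $E$. Indeed, by (1) a fault on a fused qubit only relabels an outcome.

**(N2)** The outputs of a network can be fused to further components in the same round of measurements. By (1), applying the correction to such an output is the same as multiplying the next outcome by it. We may therefore reason as if intermediate corrections were actually applied.

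**(N3)** Consider a circuit made of preparations of $|0\rangle$ and $|+\rangle$, the four gates above, measurements of $X$ or $Z$, and Pauli operators depending on earlier outcomes. Replace each preparation and gate by its component and each connection by a fusion. Replace each measurement by a fusion with $|+\rangle$ or $|0\rangle$.

Fusing $\chi$ with the first half of $(1\otimes U)\Phi$ yields $UP\chi$, and all Pauli operators can be commuted to the end. We thus obtain a network with the same effect as the circuit [GC99]. A fault on a component acts as Pauli errors just before and after the corresponding operation.

**(N4)** A fusion can be stretched by inserting a *wire*, that is, a chain of Bell pair components fused in series. Faults on the wire are equivalent to a fault on the component at either end. An output can be moved by a wire in the same way.

A network is *laid out with density $\delta$* if its components are assigned to sites, at most $\delta$ to each site, and fused components are within distance one of each other.

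**Lemma 3.2.** *A network laid out with density $\delta$, whose rule runs in polynomial time, is executed by a one-shot circuit of size $O(\delta)$. Each location can be charged to one component, in such a way that a Pauli error at the location is equivalent to a fault on that component. Each component is charged $O(1)$ times.*

*Proof.* Prepare each component at its site, perform each fusion with a CNOT, a Hadamard gate and two measurements, and apply the correction. A Pauli error during the preparation of a component, or on an idle or output qubit, is a fault on the component concerned. A Pauli error during a fusion only changes its outcome. By (1) it can be charged to either of the two components. ∎

The *position* of a location is the site of the component to which it is charged.

### 3.2 Fusing code blocks

The next Lemma is the principle behind Knill's error correction [Kni05].

**Lemma 3.3.** *Let $V$ be a real encoding isometry of a stabilizer code. Fuse two code blocks, carrying Pauli errors $E_1$ and $E_2$, qubit by qubit. Any outcome $P$ that can occur has the same syndrome as $E_1E_2$, and*
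$$\langle P|(E_1V\otimes E_2V)\propto\langle Q|,\qquad Q=V^*PE_1E_2V,$$
*is a fusion of the logical qubits. If a decoder finds $E_1E_2$ up to a stabilizer, then the logical outcome $Q$ can be computed from $P$.*

*Proof.* By (1), and because $V^T=V^*$, the left hand side is proportional to $\langle\Phi|(1\otimes V^*PE_1E_2V)$. The operator $V^*PE_1E_2V$ vanishes unless $PE_1E_2$ commutes with all stabilizers. In that case it is a logical Pauli operator, and it changes at most by a sign when $E_1E_2$ is multiplied by a stabilizer. ∎

## 4 Filling the blocks

We now pass from the code on $\Sigma_M$ to the code on $\Sigma_{bM}$. As in [BV23], the flat configurations with prescribed coarse data form a single free orbit of the gauge transformations at the new vertices. We generate this orbit by choosing free bits on a spanning forest. Any coarse flux ends up on one fine face of its block.

**Lemma 4.1.** *There is an absolute constant $\delta_R$ such that for every $b\ge2$ there is a circuit $R$, made of preparations and CNOT gates, with the following properties on one layer.*

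1. *$RV_M=V_{bM}$.*
2. *As a network, $R$ can be laid out on the fine lattice with density $\delta_R$. An input stored at the coarse site $z$ enters at the site $bz$, and each output sits at the site of its edge.*
3. *A Pauli error on an input at site $x$, or a fault on a component at site $x$, causes a Pauli error supported in $\mathcal B(x,2b)$.*

*Proof.* The circuit has two stages.

*Edges.* A coarse edge consists of fine edges $e_1,\dots,e_b$, and its input is placed on $e_1$. For $i=1,\dots,b-1$, prepare $e_{i+1}$ in $|+\rangle$ and apply a CNOT from $e_{i+1}$ to $e_i$. This yields the uniform superposition of all bit strings whose sum is the input bit.

*Faces.* Give a coarse face the coordinates $[0,b]^2$. Prepare in $|+\rangle$ the vertical edges from $(x,y)$ to $(x,y+1)$ with $0<x<b$ and $0\le y\le b-2$. Prepare the other interior edges in $|0\rangle$.

Go through the fine faces of the lowest $b-1$ rows from bottom to top. In each, add the bottom, left and right edges to the top edge with three CNOTs. Then go through the first $b-1$ faces of the top row from left to right. In each, add the other three edges to the right edge. All fine faces are now flat, except that the last one carries the flux of the coarse face.

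A flat coarse configuration is thus mapped to the uniform superposition of all flat fine configurations having the prescribed sums along the coarse edges. Taking these sums induces the canonical isomorphism on $H^1$. This proves item 1.

Each qubit takes part in at most eight gates, and each gate acts on qubits within distance one. Place every gate at the site of its target. Insert an identity gate at a qubit's own site before and after each of its gates, and apply (N3). This proves item 2.

Under a CNOT, $X$ errors spread from control to target and $Z$ errors from target to control. In the first stage, errors stay on their coarse edge. In the second stage, the fine edges that lie on coarse edges are only used as controls. An $X$ error on such an edge spreads only into the interiors of the adjacent coarse faces. An $X$ error in the interior of a coarse face stays there. A $Z$ error in the interior reaches at most the boundary of that face and stops. Every error is therefore confined to two adjacent closed coarse faces, which proves item 3. ∎

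It is essential that $\delta_R$ does not depend on $b$.

## 5 Protecting the coarse qubits

In this section we show that a network on a coarse lattice can be simulated on a fine lattice, with single faults removed and with a density that does not depend on the original density.

Let $W$ be the encoding isometry of the quantum Golay code, which encodes one qubit in 23 and has distance seven (see for example [Ste03]). It has real entries. The following Lemma is proven in Appendix A.

**Lemma 5.1.** *For each type of component there is a network, called its gadget, that realises the same state with every qubit encoded by $W$. If at most one component of the gadget is faulty, then the error on its corrected output acts on at most one qubit.*

Fix also a network realising $(W\otimes1)\Phi$. Let $g$ be the largest number of components in this network and in the gadgets.

**Proposition 5.2.** *Let $\mathcal N$ be laid out with density $\delta$ and with at most $2\lambda$ outputs per site. Let $b\ge25g(\delta+2\lambda)$. Then there is a network $\mathcal N'$, laid out on the $b$ times finer lattice with density $9+2\lambda$, with the following properties.*

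1. *Its outputs correspond to those of $\mathcal N$, and an output at $z$ now sits at $bz$.*
2. *Its components are partitioned into groups $\Gamma_c$ and $\Gamma_o$, labeled by the components $c$ and the outputs $o$ of $\mathcal N$. A group whose label sits at $z$ lies in $\mathcal B(bz,2b)$.*
3. *For any faults and outcomes, the corrected output of $\mathcal N'$ is $\propto E\chi$. Here $\chi$ is a corrected output of $\mathcal N$ with faults only on those $c$ for which $\Gamma_c$ has at least two faulty components. The Pauli operator $E$ acts only on those $o$ for which $\Gamma_o$ has a faulty component.*

*Proof.* We first encode the network and then lay it out.

*Encoding.* Teleport each output of $\mathcal N$ through an additional Bell pair at the same site, called its *terminal*. Denote the resulting network by $\mathcal N^+$. A fault on a terminal only causes a Pauli error on its output.

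Replace each component of $\mathcal N$ by its gadget, each terminal by the network for $(W\otimes1)\Phi$, and each fusion by 23 fusions of corresponding qubits. The new rule converts each set of 23 outcomes into a logical outcome, using Lemma 3.3 and minimum weight decoding. It then applies the rule of $\mathcal N^+$.

Call a component of $\mathcal N$ *bad* if its gadget has at least two faulty components. Call a terminal bad if its network has at least one. By (N1), each of these networks delivers its state up to a Pauli error. This error has weight at most one unless the component is bad, and it is trivial for a terminal that is not bad.

By Lemma 3.3, each fusion of two blocks acts on the logical qubits as $\langle Q|$ for some $Q$. If neither end is bad, the total error has weight at most two, and the rule reports $Q$ correctly. Otherwise it may report some other $Q'$. By (1), $\langle Q|$ is then proportional to $\langle Q'|$ preceded by a Pauli error on the qubit at a bad end. The run is therefore a run of $\mathcal N^+$ with faults on bad components only.

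*Layout.* Each new component inherits the coarse site of the component that it helps to replace. There are at most $g(\delta+2\lambda)$ of them per coarse site. By greedy colouring we can give them colours in $\{0,\dots,b-1\}$, such that distinct components whose coarse sites are within distance two have different colours. Place the component with coarse site $z$ and colour $i$ at the site $bz+(i,i)$.

For each fusion, order its two components. Join them by a wire that first follows the row of the first component and then the column of the second. This wire only visits blocks within coarse distance one of both ends.

Suppose that the horizontal parts of several wires pass through one fine site. Their first components have the same colour and coarse sites within distance two, so they coincide. A component has at most four qubits, so there are at most four such wires. The same holds for the vertical parts.

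Finally, move each output to the corner $bz$ by a wire inside its own block. The density is at most $1+4+4+2\lambda$.

Let $\Gamma_c$ consist of the gadget of $c$, together with the wires whose first component belongs to this gadget. Define $\Gamma_o$ in the same way, including the output wire. By (N4), faults on a wire can be moved to its first component. The three claims follow. ∎

## 6 The circuit and its residual error

### 6.1 Construction

Fix $\Sigma$ and $\lambda$. Any stabilizer state $V_1\phi$ is prepared by a Clifford circuit. By (N3) and (N4) it is realised by a laid out network $\mathcal N_K$, with each output at the site of its edge. There are only finitely many $\phi$, so these networks have density at most some $\delta_{\rm top}$. Put
$$\delta=\max\{\delta_{\rm top},\;9+2\lambda+\lambda\delta_R\},$$
and take any
$$b\ge\max\{100,\;25g(\delta+2\lambda)\}.$$

For $k=K-1,\dots,0$, define $\mathcal N_k$ to be the network $\mathcal N_{k+1}'$ of Proposition 5.2, followed by $R$ on each layer. By induction, $\mathcal N_k$ is laid out with density $\delta$ and realises $V_{b^{K-k}}\phi$. Its rule consists of polynomially many table look-ups and updates of Pauli operators.

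Our circuit is the one that executes $\mathcal N_0$ according to Lemma 3.2. Its size does not depend on $K$. If $\Sigma$ is planar, we choose $\mathcal N_K$ inside the smallest rectangle containing $\Sigma$. Each later step stays in the rectangle of blocks above the sites already used. This gives the bound on the extent of the circuit stated after Theorem 2.1.

### 6.2 Location of the errors

Put $r_k=100\,b^{k+1}$. We use the notion of a chunk from [BH13].

**Definition 6.1.** A *$0$-chunk* is a single location. A *$k$-chunk* is a disjoint union of two $(k-1)$-chunks whose positions form a set of diameter at most $r_k$.

For a set $F$ of locations, a ball $\mathcal B(y,5b^{j+1})$ is a *$j$-ball of $F$* if $F$ contains a $j$-chunk lying in $\mathcal B(y,3b^j)$. We let $S(F)$ be the union of all $j$-balls of $F$ for all $j\ge0$.

**Proposition 6.2.** *If $F$ contains no $K$-chunk, then the output of the circuit is $V_L\phi$ up to errors on $S(F)$.*

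*Proof.* Dilate the faulty operations and expand them in Pauli operators. The set $S(F)$ depends only on $F$, so by linearity it suffices to treat Pauli errors.

Give a component or output of $\mathcal N_k$ at site $z$ the position $b^kz$. Let $F_0$ be the set of components to which a faulty location is charged. Let $F_{k+1}$ be the set of components $c$ of $\mathcal N_{k+1}$ such that $\Gamma_c$ contains at least two elements of $F_k$.

We first show that each $c\in F_k$ has a $k$-chunk of $F$ within distance $3b^k$. Moreover, this chunk consists of locations charged to descendants of $c$ under the repeated passage from components to their groups. This is clear for $k=0$.

For $c\in F_{k+1}$, take two elements of $F_k$ in $\Gamma_c$. Groups are disjoint, so these two components have disjoint descendants and hence disjoint chunks. The union of the two chunks lies within distance $2b^{k+1}+3b^k\le3b^{k+1}$ of $c$, and is a $(k+1)$-chunk. In particular, $F_K$ is empty.

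Next we show by downward induction on $k$ the following claim. For any faults on $F_k$, the corrected output of $\mathcal N_k$ is proportional to its target state times a Pauli error. Each qubit of this error lies within distance
$$4b^{j+1}+2\,(b^{k+1}+\dots+b^{j})\tag{2}$$
of an element of $F_j$, for some $k\le j<K$. The bracket is empty for $j=k$.

For $k=K$ there are no faults. For $k<K$, Proposition 5.2 and Lemma 4.1 leave three sources of error.

- The errors on the output of $\mathcal N_{k+1}$, with faults on $F_{k+1}$, enter $R$. They spread by at most $2b^{k+1}$.
- A fault in a group $\Gamma_o$ causes an error on an input of $R$ within distance $2b^{k+1}$. This spreads by at most another $2b^{k+1}$.
- A fault in $R$ causes an error within distance $2b^{k+1}$.

This proves the claim. For $k=0$ the quantity (2) is at most $5b^{j+1}$, so the error lies in $S(F)$. ∎

## 7 Correctability

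It remains to show that large chunks are unlikely, and that $S(F)$ is correctable when they are absent.

### 7.1 Chunks and clusters

**Lemma 7.1.** *Suppose that there are at most $C_0$ locations at each position. There is a constant $\mu$, depending only on $C_0$ and $b$, such that a given location belongs to a $k$-chunk of $F$ with probability at most $(\mu p)^{2^k}$.*

*Proof.* Let $n_k$ be the largest number of $k$-chunks that contain a given location. Such a chunk is the union of a $(k-1)$-chunk containing this location and a $(k-1)$-chunk containing a location within distance $r_k$. Hence $n_0=1$ and
$$n_k\le C_0(2r_k+1)^2\,n_{k-1}^2 .$$
It follows that
$$2^{-k}\log n_k\le\sum_{j\ge1}2^{-j}\log\big(C_0(2r_j+1)^2\big)=:\log\mu<\infty .$$
Each $k$-chunk has $2^k$ elements, so it is contained in $F$ with probability at most $p^{2^k}$. ∎

**Lemma 7.2.** *If $F$ contains no $(K-2)$-chunk, then $S(F)$ is a disjoint union of clusters with the following properties. Each cluster has a level $k\le K-3$ and lies in a ball of radius $r_k$. It is at distance more than $4r_k$ from all other clusters of level at least $k$.*

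*Proof.* Put $S_0=S(F)$. Call $x\in S_k$ *isolated* if there is no $y\in S_k$ with $r_k<|x-y|\le5r_k$. In that case $S_k\cap\mathcal B(x,r_k)$ is a cluster of level $k$. It is at distance more than $4r_k$ from the rest of $S_k$, and two such clusters are equal or disjoint. Remove all of them to obtain $S_{k+1}$. We must show that $S_{K-2}$ is empty.

We claim that every $x\in S_k$ satisfies one of the following:

(a) $F$ contains a $k$-chunk lying in $\mathcal B(x,r_k/4)$;

(b) $x$ is within distance $r_k/10$ of a $j$-ball of $F$ with $j>k$.

For $k=0$ this follows from Definition 6.1. A point $x\in S_{k+1}$ is not isolated in $S_k$, so there is $y\in S_k$ with $r_k<|x-y|\le5r_k$.

If both $x$ and $y$ satisfy (a), then their chunks are disjoint. Their union is a $(k+1)$-chunk within distance $5.25\,r_k\le r_{k+1}/4$ of $x$.

Otherwise $x$ is within distance $5.1\,r_k\le r_{k+1}/10$ of a $j$-ball with $j\ge k+1$. If $j>k+1$, this is (b). If $j=k+1$, the chunk belonging to that ball lies within distance
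$$r_{k+1}/10+5b^{k+2}+3b^{k+1}\le r_{k+1}/4$$
of $x$, which is (a). This proves the claim.

For $k=K-2$, both alternatives imply that $F$ contains a $(K-2)$-chunk. ∎

### 7.2 The decoder

A *defect* is a violated generator. We use a version of the decoder of [BH13], which proceeds in steps $k=0,\dots,K-3$.

In step $k$ it considers each nonempty set $D$ of remaining defects that has diameter at most $3r_k$ and is at distance more than $3r_k$ from the other remaining defects. It uses linear algebra to look for a Pauli operator, supported within distance $3r_k$ of $D$, whose syndrome is exactly $D$. If there is one, the decoder applies it and deletes $D$.

The following Lemma says that a neutral error in a small region is harmless. It is proven in Appendix B.

**Lemma 7.3.** *For any shape and any $L\ge100$, a Pauli operator with trivial syndrome that is supported in a ball of radius $L/4$ is a stabilizer, up to a phase.*

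**Proposition 7.4.** *If $F$ contains no $(K-2)$-chunk, then $S(F)$ is correctable.*

*Proof.* Write an error supported on $S(F)$ as a product of operators $E_Q$, one for each cluster $Q$ of Lemma 7.2. The defects of $E_Q$ lie within distance one of $Q$, and different clusters have disjoint sets of defects. We show by induction that, before step $k$, only clusters of level at least $k$ have defects left.

Defects of different such clusters are more than $4r_k-2>3r_k$ apart. Each set $D$ treated in step $k$ therefore belongs to a single cluster, and we charge the correction to that cluster. Let $\tilde E_Q$ be the product of $E_Q$ and the corrections charged to $Q$ so far. Its syndrome is the set of remaining defects of $Q$.

Let $Q\subseteq\mathcal B(x,r_k)$ have level $k$. Before step $k$, the operator $\tilde E_Q$ is supported within distance $r_k+1+3r_{k-1}\le1.1\,r_k$ of $x$. Its defects lie within distance $r_k+1$ of $x$. If there are any, they form one of the sets $D$ of step $k$, and $\tilde E_Q$ itself is an admissible correction. They are thus deleted, which completes the induction.

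At the end, $\tilde E_Q$ has trivial syndrome. It is supported in a ball of radius $5r_{K-3}=500\,b^{K-2}\le L/4$. By Lemma 7.3 it is a stabilizer. ∎

### 7.3 Proofs of the main results

*Proof of Theorem 2.1.* Take the circuit of Section 6.1 and put $p_0=1/(2\mu)$. By Propositions 6.2 and 7.4, the conclusion of item 1 holds whenever $F$ contains no $(K-2)$-chunk. There are $O(L^2)$ locations, and $2^{K-2}=L^\kappa/4$. By Lemma 7.1 the probability of such a chunk is at most
$$O(L^2)\,2^{-L^\kappa/4}\,(p/p_0)^{L^\kappa/4}\le C\,(p/p_0)^{L^\kappa/4}.$$

If a site belongs to $S(F)$, then for some $j$ there is a $j$-chunk of $F$ within distance $6b^{j+1}$ of it. Since $\mu p\le1/2$, this has probability at most
$$\sum_{j\ge0}O(b^{2j+2})\,(\mu p)^{2^j}\le Cp .$$
This proves item 2. ∎

*Proof of Theorem 2.2.* Choose $b$ large enough for two layers on a single patch and on a pair of neighbouring patches.

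In round $t$, consider each gate $U_0$ of the $t$-th Clifford step, with the identity on idle patches. Run the network of Section 6.1 for the logical state $(1\otimes U_0)\Phi$ on two fresh layers over the patches concerned. Fuse the first layer with the data, qubit by qubit. The second layer becomes the new data.

By (N2), this is a single one-shot circuit. Its size is bounded, because each site is used by a bounded number of these networks and measured qubits can be reused. Errors on the old data during this round, and errors in the new fusions, are charged to the components carrying the corresponding qubits of the first layer.

The rule computes the logical outcome $Q$ by Lemma 3.3, using the decoder of Section 7.2. It then applies a physical Pauli operator representing $U_0QU_0^*$ to the new data.

Let $F^t$ be the set of faulty locations in round $t$, with $F^0=\emptyset$. Suppose that none of the sets $F^{t-1}\cup F^t$ contains a $(K-2)$-chunk. As before, it suffices to treat Pauli errors. We claim that after round $t$ the data is the correct code state up to errors on $S(F^t)$.

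By the induction hypothesis and Proposition 6.2, the errors on the two blocks fused in round $t$ are supported in
$$S(F^{t-1})\cup S(F^t)\subseteq S(F^{t-1}\cup F^t).$$
This set is correctable by Proposition 7.4, so $Q$ is computed correctly. The logical teleportation therefore applies $U_0$. The only remaining error is the one on the second layer, which lies in $S(F^t)$. This proves the claim.

The final set $S(F^T)$ is correctable. Two consecutive rounds contain $O(NL^2)$ locations, with boundedly many at each position. Lemma 7.1 and a union bound over $t$ give the stated probability. ∎

The proof also covers an input prepared by the circuit of Theorem 2.1, which then plays the role of round zero.

## 8 Discussion and outlook

We have shown that fault-tolerant preparation and error correction of surface codes require neither a growing number of measurement rounds nor a third dimension. The construction gives the charges at scale $b^k$ a protection of $k$ levels of concatenation. This is affordable because the number of charges falls faster with $k$ than the cost of protecting each one grows.

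The networks start from a product of few-qubit stabilizer states. The low-temperature Gibbs state of the sum of their stabilizer generators is this product state with rare independent faults. A correctable toric code state can therefore be extracted by local measurements from a thermal state in two dimensions, as was known in three [RBH05].

The result has limitations. Our constants are far from practical and the exponent $\kappa$ is small. The residual error has low density and is correctable, but we do not claim that it is local stochastic: our bound for an error of length $b^k$ is only exponential in $2^k$. The circuit is also not periodic. We do not know whether a periodic circuit can be fault-tolerant, or whether a failure probability exponentially small in $L$ can be reached at bounded density.

Finally, we have treated only Clifford operations and the gauge group $\mathbb Z_2$. For non-abelian quantum double models the filling step is no longer a Clifford circuit, so it cannot be collapsed by teleportation in the same way. It would be interesting to know which of these models admit a fault-tolerant preparation in constant depth.

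## Appendix A. Gadgets

*Proof of Lemma 5.1.* By (N3) it suffices to give circuits. Consider first $|0\rangle$, $|+\rangle$, the Bell pair and the CNOT component. In each case the encoded state $\sigma$ is the uniform superposition over a linear space of bit strings. A qubitwise CNOT between two copies therefore preserves $\sigma\otimes\sigma$. Moreover, an $X$-type error is determined, up to a stabilizer of $\sigma$, by its syndrome with respect to all $Z$-type stabilizers of $\sigma$. The same holds with $X$ and $Z$ exchanged.

An *$X$-filter* takes three copies of $\sigma$. It applies qubitwise CNOTs from the first copy to the second and to the third, and measures those two copies in the $Z$ basis. This gives two syndromes. If they agree, it applies to the first copy an $X$-type operator with that syndrome. Otherwise it does nothing. A *$Z$-filter* is defined by exchanging the two bases and reversing the CNOTs.

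The gadget prepares nine copies of $\sigma$ by separate circuits. It passes them through three $X$-filters, and passes the three results through one $Z$-filter.

Suppose that the single fault occurs in the preparation of one copy. If this is the first copy of its $X$-filter, both syndromes equal that of its $X$ error, which is removed. If it is another copy, one syndrome vanishes and no $X$ error reaches the output of the filter. In both cases the $Z$-filter receives at most one copy with an error, and this error is of $Z$ type. The same argument shows that it is removed.

Suppose instead that the fault occurs inside a filter, at the $i$-th qubit of the copies. All gates act qubitwise, so the error stays on the $i$-th qubits. Every syndrome is then trivial or that of an error on the $i$-th qubit. Each correction is thus equivalent to the identity or to an error on that qubit, and the final error acts on the $i$-th qubit only.

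For the two remaining components, apply $H$ or $\sqrt Z$ to every qubit in one block of the encoded Bell pair. On the Golay code this implements the logical $H$ or $\sqrt Z$, in the second case up to a logical $Z$ that is absorbed into the rule. A single fault still affects at most one qubit. ∎

## Appendix B. Small logical operators

*Proof of Lemma 7.3.* We can treat each layer separately. Let $v$ be a point of the coarse grid nearest to the center of the ball. Let $\Delta$ be the part of $\Sigma_L$ inside $\mathcal B(v,\lfloor0.9L\rfloor)$, and call its intersection with the boundary of this square the *rim*.

The support of the operator lies in $\Delta$ and stays away from the rim. By the definition of a shape, $\Delta$ is a union of consecutive quadrants. Unless it is empty, it is therefore a disc with a connected rim.

The $Z$ part of the operator is a cycle in $\Delta$. It is hence a product of face generators.

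The $X$ part is a flat configuration on $\Delta$. It is hence the coboundary of a function $\varphi$ on the vertices of $\Delta$. The configuration vanishes on the connected rim, so we can choose $\varphi=0$ there. The $X$ part then equals the product of the $A_w$ with $\varphi(w)=1$. ∎

## References

[AB08] D. Aharonov and M. Ben-Or. Fault-tolerant quantum computation with constant error rate. *SIAM J. Comput.* 38 (2008), 1207.

[AV08] M. Aguado and G. Vidal. Entanglement renormalization and topological order. *Phys. Rev. Lett.* 100 (2008), 070404.

[Bar+23] S. Bartolucci et al. Fusion-based quantum computation. *Nat. Commun.* 14 (2023), 912.

[BGKT20] S. Bravyi, D. Gosset, R. König and M. Tomamichel. Quantum advantage with noisy shallow circuits. *Nat. Phys.* 16 (2020), 1040.

[BH13] S. Bravyi and J. Haah. Quantum self-correction in the 3D cubic code model. *Phys. Rev. Lett.* 111 (2013), 200501.

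[BHV06] S. Bravyi, M. B. Hastings and F. Verstraete. Lieb-Robinson bounds and the generation of correlations and topological quantum order. *Phys. Rev. Lett.* 97 (2006), 050401.

[BKE10] T. Barthel, M. Kliesch and J. Eisert. Real-space renormalization yields finite correlations. *Phys. Rev. Lett.* 105 (2010), 010502.

[BL24] T. Bergamaschi and Y. Liu. On fault tolerant single-shot logical state preparation and robust long-range entanglement. arXiv:2411.04405.

[Bom15] H. Bombín. Single-shot fault-tolerant quantum error correction. *Phys. Rev. X* 5 (2015), 031043.

[BV23] A. Bols and S. Vadnerkar. Classification of the anyon sectors of Kitaev's quantum double model. arXiv:2310.19661.

[Cam19] E. T. Campbell. A theory of single-shot error correction for adversarial noise. *Quantum Sci. Technol.* 4 (2019), 025006.

[CGK26] C. V. Coane, S. Gu and A. Kubica. Fault tolerant quantum phases of matter. arXiv:2609.39879.

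[DKLP02] E. Dennis, A. Kitaev, A. Landahl and J. Preskill. Topological quantum memory. *J. Math. Phys.* 43 (2002), 4452.

[DRS12] B. Durand, A. Romashchenko and A. Shen. Fixed-point tile sets and their applications. *J. Comput. Syst. Sci.* 78 (2012), 731.

[Gac01] P. Gács. Reliable cellular automata with self-organization. *J. Stat. Phys.* 103 (2001), 45.

[GC99] D. Gottesman and I. L. Chuang. Demonstrating the viability of universal quantum computation using teleportation and single-qubit operations. *Nature* 402 (1999), 390.

[HK26] D. Harley and R. König. Fault-tolerant one-shot entanglement generation with constant-sized quantum devices in the plane. arXiv:2604.05870.

[Kit03] A. Kitaev. Fault-tolerant quantum computation by anyons. *Ann. Phys.* 303 (2003), 2.

[Kni05] E. Knill. Quantum computing with realistically noisy devices. *Nature* 434 (2005), 39.

[KV22] A. Kubica and M. Vasmer. Single-shot quantum error correction with the three-dimensional subsystem toric code. *Nat. Commun.* 13 (2022), 6272.

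[LLKH22] T.-C. Lu, L. A. Lessa, I. H. Kim and T. H. Hsieh. Measurement as a shortcut to long-range entangled quantum matter. *PRX Quantum* 3 (2022), 040337.

[LZB17] C.-Y. Lai, Y.-C. Zheng and T. A. Brun. Fault-tolerant preparation of stabilizer states for quantum Calderbank-Shor-Steane codes by classical error-correcting codes. *Phys. Rev. A* 95 (2017), 032339.

[RBH05] R. Raussendorf, S. Bravyi and J. Harrington. Long-range quantum entanglement in noisy cluster states. *Phys. Rev. A* 71 (2005), 062313.

[Ste03] A. M. Steane. Overhead and noise threshold of fault-tolerant quantum error correction. *Phys. Rev. A* 68 (2003), 042322.

[TVV23] N. Tantivasadakarn, A. Vishwanath and R. Verresen. Hierarchy of topological order from finite-depth unitaries, measurement, and feedforward. *PRX Quantum* 4 (2023), 020339.

[Zho+25] H. Zhou et al. Low-overhead transversal fault tolerance for universal quantum computation. *Nature* (2025), arXiv:2406.17653.
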